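\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\e}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title[Complex singularities for Navier--Stokes]{Complex singularities of
solutions to the Navier--Stokes equations via pruned branching trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

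\begin{abstract}
The energy spectrum of a smooth periodic solution of the unforced
Navier--Stokes equations decays at least exponentially. It is shown that
typically it decays no faster. In every dimension $d\ge2$, for almost every
real trigonometric polynomial of sufficiently high degree as initial
condition, and at almost every time of existence, the solution has complex
singularities at a finite distance from the real domain.

The proof uses pruned sums over branching trees of Fourier modes. It also
produces complex valued solutions of the two dimensional Navier--Stokes
equations that blow up in finite time.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the behaviour at high frequencies of solutions
$u=\sum_k u_k(t)\e^{\im k\cdot x}$ to the Navier--Stokes equations
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u+\nabla P=\nu\Delta u+f,\qquad \dv u=0,\qquad u(0)=u^0,
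\end{equation}
on the torus $(\R/2\pi\Z)^d$, $d\ge2$. Suppose that the force $f$ is zero or
a trigonometric polynomial. By the work of Foias and Temam \cite{FT} (see
also Doering and Titi \cite{DT}), the radius of analyticity
$$
\rad u(t)=\liminf_{|k|\to\infty}\frac1{|k|}\log\frac1{|u_k(t)|}
$$
of a strong solution is positive for $t>0$. We ask whether it is finite. In
other words, does the non-linearity create singularities in the complex
domain, or is $u(t)$ entire, as it is for the heat equation?

This is the mathematical form of an old question on the far dissipation range
of turbulence. Kraichnan \cite{Kr} predicted that the energy at wave number
$\kappa$ decays like $\e^{-c\kappa}$, up to powers of $\kappa$. The models of
Townsend \cite{To} and Pao \cite{Pao} give instead $\e^{-c\kappa^2}$ and
$\e^{-c\kappa^{4/3}}$, and so describe entire velocity fields. Complex
singularities underlie the theory of intermittency of Frisch and Morf
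\cite{FM} and the numerical method of Sulem, Sulem and Frisch \cite{SSF}.
Bardos et al.\ \cite{BFPRT} proved that they are absent if the Laplacian is
replaced by an exponentially growing dissipation. For \eqref{NS} itself the
evidence has been numerical or formal. We know of no earlier proof that even
one unforced periodic solution has finite radius at a positive time.

Our first aim is to answer this question. We show (Theorem \ref{thm:main})
that, for all $d\ge2$ and $\nu>0$,
$$
\rad u(t)<\infty
$$
for almost every real trigonometric polynomial $u^0$ of sufficiently high
degree and almost every time of existence. There is no restriction on the
size of $u^0$, and the force may be zero or generic. Moreover, on averaging
over any compact set of such data and times with positive measure,
$$
\e^{-C\kappa}\le\Bigl\langle\sum_{\kappa\le|k|\le3\kappa}|u_k(t)|^2\Bigr\rangle
\le\e^{-c\kappa}\qquad\text{for all large }\kappa .
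$$
Some data have to be excluded, since unforced shear flows are entire.

Our second aim concerns complex valued solutions, for which the energy
inequality is lost. Li and Sinai \cite{LS1} obtained finite time blow-up in
$\R^3$, by a renormalisation argument with a computer-assisted step. Blow-up
is also known for the complex Burgers equation (Pol\'a\v cik and \v Sver\'ak
\cite{PS}, Li and Sinai \cite{LS2}). To our knowledge the two dimensional
Navier--Stokes equations have remained open. We prove (Theorem
\ref{thm:blow}) that they too have complex solutions which blow up, with no
force and with a trigonometric polynomial as initial condition. The recently
announced real blow-up in three dimensions (see the discussion in Cheskidov,
Dai and Palasek \cite{CDP}) is driven by a smooth force, and addresses
neither of our questions.

The method resembles that of Bl\"omker, Romito and Tribe \cite{BRT}, who developed
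the cascade of Le Jan and Sznitman \cite{LJS}. They write each Fourier mode as
an average over branching trees, and dominate the trees by a scalar comparison
equation. Where that is too crude they prune the trees, identify the PDE
solved by the pruned average, and study it by PDE methods. They use this plan
to prove convergence. We follow them in using a Fourier expansion and a scalar
comparison, but with a different pruning rule, to prove
divergence. The small trees are summed with their signs, and the comparison
is applied only to the large ones. This shows that the pruned sums are close
to an explicit solution with a pole. The pole is stable, while a pruned sum is
entire. Hence a pruned sum cannot solve the equation too accurately, and this
bounds from below the trees that were cut away.

Several other ingredients are borrowed. Solutions with one-sided spectrum
appear in Caflisch \cite{Ca}, Pauls et al.\ \cite{PMFB} and \cite{LS1}. The
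pole belongs to the stagnation point flows of Proudman and Johnson \cite{PJ},
and plays the role of the fixed point in \cite{LS1}. Shooting in similarity
variables follows Bricmont and Kupiainen \cite{BK} and Merle and Zaag
\cite{MZ}. Passing from one divergent series to almost all by potential theory
is an idea used for normal forms by Ilyashenko and by P\'erez-Marco \cite{PM}.

Section \ref{s:set} gives the setting, and Section \ref{s:tree} the tree
expansion. The comparison argument is in Section \ref{s:comp}, and the lower
bound in Section \ref{s:prune}. The two theorems are deduced in Section
\ref{s:sing}.

\section{The setting and an example}\label{s:set}
\subsection{Existence and holomorphic dependence}
The substitution $u(t)=\nu\tilde u(\nu t)$, $f=\nu^2\tilde f$ reduces all our
statements to the case $\nu=1$, which we assume from now on. Let $\W$ be the
space of $\C^d$-valued, divergence free fields of mean zero with
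$\|u\|=\sum_k|u_k|<\infty$. The force $f\in\W$ does not depend on time. If
$\mathsf P$ is the Leray projection, then
\begin{equation}\label{smooth}
\|\e^{t\Delta}\mathsf P\dv(u\otimes v)\|\le(\re t)^{-1/2}\|u\|\,\|v\|,
\qquad \re t>0 .
\end{equation}
The contraction principle therefore gives a unique maximal mild solution
$u\in C([0,T^*),\W)$. The time $T^*=T^*(u^0,f)$ is bounded below on bounded
sets of data, and $\|u(t)\|$ is unbounded if $T^*<\infty$.

To allow complex times we consider, for $\re t>0$, the equation
\begin{equation}\label{mild}
v(s)=\e^{st\Delta}u^0+t\int_0^s\e^{(s-s')t\Delta}
\bigl[f-\mathsf P\dv(v\otimes v)(s')\bigr]\,ds'
\end{equation}
for $v\in C([0,1],\W)$. It has at most one solution, by \eqref{smooth}. For
real $t$ it has one exactly when $t<T^*$, and then $v(1)=u(t)$.

\begin{lemma}\label{l:hol}
Let $Z$ be a finite dimensional complex subspace of $\W\times\W$. The set
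$\sO$ of those $(u^0,f,t)\in Z\times\{\re t>0\}$ for which \eqref{mild} has a
solution is open, and contains $\{0\}\times\{\re t>0\}$. The map
$U(u^0,f,t)=v(1)$ is holomorphic from $\sO$ to $\W$.
\end{lemma}
\begin{proof}
The right-hand side of \eqref{mild} is a holomorphic function of
$(v,u^0,f,t)$ with values in $C([0,1],\W)$, since it is the locally uniform
limit of its projections on finitely many modes. By \eqref{smooth}, its
derivative in $v$ is a Volterra operator with kernel $O((s-s')^{-1/2})$, and
so has spectral radius zero. The holomorphic implicit function theorem
applies at every solution. For zero data, $v=0$ is a solution.
\end{proof}

\subsection{The Burgers equation}
Consider $\partial_tu+u\partial_xu=\partial_x^2u$, and look for a solution
$u=\im\sum_{n\ge1}a_n(t)\e^{\im nx}$. Then
$$
\dot a_n=-n^2a_n+\frac n2\sum_{l+m=n}a_la_m .
$$
For positive data all trees contribute with the same sign. The system is its
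own comparison equation, and any one tree gives a lower bound. This is the
mechanism in Montgomery-Smith \cite{MS}. It is not available for \eqref{NS},
where the interaction of two modes changes sign, and vanishes when their
frequencies are parallel. What does carry over is the presence of a pole, as
in the solution $a_n=2\e^{-nt}$.

\subsection{Two dimensional flows in a complex variable}
Let $d=2$, $f=0$ and $u=(-\partial_2\psi,\partial_1\psi)$. The vorticity
equation is
$$
\partial_t\Delta\psi+\partial_1\psi\,\partial_2\Delta\psi
-\partial_2\psi\,\partial_1\Delta\psi=\Delta^2\psi .
$$
For functions of $(X,y,t)$ and for $\delta>0$, define
$\Box_\delta=\partial_X^2-\delta\partial_y^2$ and
$$
J(F,G)=F_yG_X-F_XG_y,\qquad
\sN_\delta\phi=(\delta\partial_t+\Box_\delta)\Box_\delta\phi
-J(\phi,\Box_\delta\phi).
$$
For any $N>0$, the substitution
\begin{equation}\label{subst}
\psi(x_1,x_2,t)=-\im\,\phi(\im Nx_1,Nx_2,N^2t)
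\end{equation}
turns the vorticity equation into $\sN_1\phi=0$. The parameter $\delta$ will
arise from a change of scale. For all $\delta$ and $b$ the function
\begin{equation}\label{pole}
\Phi_*=\frac{6y}{b-X}
\end{equation}
satisfies $\sN_\delta\Phi_*=0$, both terms being equal to $144y(b-X)^{-5}$.

\section{The tree expansion}\label{s:tree}
The construction depends on a number $\rho\ge1$ and on integers $K\ge1344$
and $N\ge24\rho$. They will be fixed, in this order, in Section
\ref{ss:lower}. We put $\sigma=1/(12\rho)$.

\subsection{The system of ODEs}
A formal series $\phi=\sum_{n\ge1}\e^{nX}g_n(y,t)$ solves $\sN_1\phi=0$ if
\begin{equation}\label{sys}
\dot g_n=-L_ng_n+\sum_{l+m=n}B_{l,m}(g_l,g_m),
\end{equation}
where $l,m\ge1$, a prime denotes $\partial_y$, and
$$
L_n=n^2-\partial_y^2,\qquad
B_{l,m}(g,\tilde g)=L_{l+m}^{-1}\bigl(m\,g'L_m\tilde g-l\,g\,L_m\tilde g'\bigr).
$$
We solve the $n$th equation in the Banach space $\sB_n$ of entire functions
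with finite norm
$$
|g|_n=\e\sigma n\,\sup_{y\in\C}|g(y)|\,\e^{-\sigma n|y|}.
$$
The normalisation is such that the function $y$ has norm one.

\begin{lemma}\label{l:ops}
The operator $L_n$ is invertible on $\sB_n$ and has norm at most
$\frac{17}{16}n^2$. Moreover,
\begin{align}
|\e^{-tL_n}g|_n&\le\e^{-n^2|t|/2}|g|_n&&\text{if }|\arg t|\le\pi/4,\label{semi}\\
|B_{l,m}(g,\tilde g)|_n&\le3n\,|g|_l\,|\tilde g|_m&&\text{if }l+m=n,\label{bil}\\
|g(y)|&\le|g|_n\,|y|\,\e^{\sigma n|y|}&&\text{if }g(0)=0.\label{point}
\end{align}
\end{lemma}
\begin{proof}
Cauchy's estimate on circles of radius $1/(\sigma n)$ gives
\begin{equation}\label{cauchy}
|g'(y)|\le|g|_n\,\e^{\sigma n|y|},
\end{equation}
and \eqref{point} follows. Since $\e\sigma\le\frac14$, it also follows that
$\partial_y^2$ has norm at most $n^2/16$ on $\sB_n$. This gives the bound on
$L_n$, the estimate \eqref{semi}, and, by a Neumann series,
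$\|L_n^{-1}\|\le\frac{16}{15}n^{-2}$. Finally, by \eqref{cauchy}, both
$m\,g'L_m\tilde g$ and $l\,g\,(L_m\tilde g)'$ have norm at most
$\frac{17}{16}nm^2|g|_l|\tilde g|_m$ in $\sB_n$. This proves \eqref{bil}.
\end{proof}

\subsection{The sum over trees}
Consider finite binary trees whose leaves carry positive integers. The
\emph{order} of a tree is the sum of these integers. A single leaf of order
$n$ is evaluated as $R_t=\e^{-tL_n}g_n(0)$. If $\T$ branches into trees
$\T_1$, $\T_2$ of orders $l$, $m$, we set
$$
R_t(\T)=\int_0^t\e^{-(t-s)L_{l+m}}B_{l,m}\bigl(R_s(\T_1),R_s(\T_2)\bigr)\,ds .
$$
This is the analogue of the evaluation in \cite{LJS,BRT}, with the branching
times integrated out. There are finitely many trees of each order. By
induction on $n$, the unique solution of \eqref{sys} is
$$
g_n(t)=\sum_{\T\text{ of order }n}R_t(\T),
$$
and it is an entire function of $t$ with values in $\sB_n$.

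From now on we take the initial condition
\begin{equation}\label{data}
g_n(y,0)=\begin{cases}6N\sin(y/N)&n\le KN,\\0&n>KN.\end{cases}
\end{equation}
It imitates the series $6y\sum_n\e^{nX}$, which behaves like \eqref{pole}
with $b=0$. By induction, $g_n$ is odd in $y$, is real for real $(y,t)$, and
has the form
\begin{equation}\label{trig}
g_n(y,t)=\sum_{q\in\Z,\ |q|\le n}g_{n,q}(t)\,\e^{\im qy/N}.
\end{equation}
Since $1/N\le\sigma$, these exponentials belong to $\sB_n$ and have norm
$\e\sigma n$.

Let $\Gamma=\{(Nn,q)\in\Z^2:n\ge1,\ |q|\le n\}$. For $k=(Nn,q)\in\Gamma$ put
$$
c_k(t)=g_{n,q}(N^2t)\,(-k_2,k_1).
$$
For $z\in\C$, let $u^z$ be the field with stream function
\begin{equation}\label{uz}
-6\im N\sin x_2\sum_{n=1}^{KN}z^n\e^{\im Nnx_1}.
\end{equation}
When $d>2$ we complete all these vectors by zeros.

\begin{lemma}\label{l:id}
If \eqref{mild} has a solution with $u^0=u^z$ and $f=0$, then the $k$th
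Fourier coefficient of $v(1)$ is $z^nc_k(t)$ for every $k=(Nn,q)\in\Gamma$.
\end{lemma}
\begin{proof}
The set $\Gamma$ is closed under addition. Hence Picard iteration, on
successive short intervals, preserves the closed subspace of planar fields
with spectrum in $\Gamma$. On this subspace the equations for the Fourier
coefficients are triangular in $n$, so they have only one solution. By
\eqref{subst} and \eqref{sys}, the functions $s\mapsto z^nc_k(st)$ form such
a solution, with the right initial values.
\end{proof}

\section{The comparison inequality}\label{s:comp}
We need to follow the series up to a distance of order $1/N$ from the pole,
for times of order $N^{-2}$. Set
$$
t_1=15\rho^2N^{-2},\qquad
\Sigma=\{|t|\le t_1,\ |\arg t|\le\pi/4\},\qquad
a_n=\sup_{t\in\Sigma}|g_n(t)|_n .
$$
Duhamel's formula along the segment $[0,t]$, together with \eqref{semi} and
\eqref{bil}, gives the scalar comparison inequality
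\begin{equation}\label{comp}
a_n\le|g_n(0)|_n+\frac6n\sum_{l+m=n}a_la_m .
\end{equation}
Used for all $n$, it yields only $a_n\le C^n$, which is not enough. So we
first sum the trees of order at most $KN$ without taking absolute values.

\begin{lemma}\label{l:head}
For fixed $\rho$ and $K$,
$$
\max_{n\le KN}\ \sup_{|t|\le t_1}|g_n(t)-6y|_n\to0\qquad\text{as }N\to\infty .
$$
\end{lemma}
\begin{proof}
We have $B_{l,m}(y,y)=n^{-2}m^2(m-l)\,y$ for $l+m=n$, and
$$
\sum_{l+m=n}m^2(m-l)=\frac n2\sum_{l+m=n}(m-l)^2=\frac{n^2(n-1)(n-2)}6 .
$$
Thus, if every $g_n$ is replaced by $6y$, the terms of order $n^2$ on the
right of \eqref{sys} cancel. What remains is $-6(3n-2)y$, of norm at most
$18n$.

Let $\theta(t)=\max_{n\le KN}|g_n(t)-6y|_n$. From
$|N\sin(y/N)-y|\le N^{-2}|y|^3\e^{|y|/N}$ and $1/N\le\sigma/2$ we get
$\theta(0)=O(N^{-2})$. As long as $\theta\le1$, Lemma \ref{l:ops} gives
$$
|\dot g_n|_n\le18n+\tfrac{17}{16}n^2\theta+39n^2\theta
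\le18KN+41K^2N^2\theta,\qquad n\le KN .
$$
By Gronwall's lemma along rays from the origin,
$$
\theta(t)\le\bigl(\theta(0)+18KNt_1\bigr)\exp(41K^2N^2t_1)=O(N^{-1}).
$$
For large $N$ this is less than one, so the bound holds for all $|t|\le t_1$.
\end{proof}

\begin{proposition}\label{p:tail}
For fixed $\rho$ and $K$, and all large $N$, we have $a_n\le7\e^{n/(2N)}$ for
every $n\ge1$.
\end{proposition}
\begin{proof}
Let $w_n=(1+n/(4N))^{-2}$. We show that $a_n\le7\e^{n/(2N)}w_n$. For
$n\le KN$ this follows from Lemma \ref{l:head}, as $\e^{n/(2N)}w_n\ge1$.
Since $\sum_lw_l\le4N$, and $w_m\le4w_n$ for $m\ge n/2$, we have
$\sum_{l+m=n}w_lw_m\le32Nw_n$. For $n>KN$ the first term in \eqref{comp}
vanishes, and by induction
$$
a_n\le\frac6n\cdot49\cdot32N\,\e^{n/(2N)}w_n
=\frac{1344N}{n}\cdot7\e^{n/(2N)}w_n .
$$
As $K\ge1344$, this completes the induction.
\end{proof}

\section{The pruned sums}\label{s:prune}
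Discarding the trees of order greater than $p$ leaves
$$
\phi^{(p)}=\sum_{n\le p}\e^{nX}g_n(y,t).
$$
This is an entire function on $\C^3$, real on $\R^3$ and odd in $y$. It solves
\begin{equation}\label{resid}
\sN_1\phi^{(p)}=-\sum_{p<n\le2p}\e^{nX}L_nr_n,\qquad
r_n=\sum_{\substack{l+m=n\\ l,m\le p}}B_{l,m}(g_l,g_m).
\end{equation}
We shall show that the right-hand side cannot be small.

\subsection{An ODE example}
The idea is easiest to see for $\Phi=yF(X)$, where $\sN_\delta\Phi=0$ becomes
$$
F_{XXXX}=FF_{XXX}-F_XF_{XX}.
$$
Write $\xi=b-X$. The linearisation at $F=6/\xi$ has the solutions
$\xi^{-\lambda}$, with $\lambda=2$, $-3$ and $\frac12(1\pm\im\sqrt{23})$. Only
$\xi^{-2}$ grows faster than the pole, and it comes from a change of $b$. One
therefore expects that a small change of the data, or of the equation, moves
the pole but cannot remove it.

For the full equation we expand in powers of $y$ and $t$, in the shrinking
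region $|y|\le\xi$, $|t|\le\xi^2$. For functions odd in $y$ this produces no
further unstable direction.

\subsection{Stability of the pole}
Let $\Pi=\{(y,t)\in\C^2:|y|\le2,\ |t|\le4\}$. The next result does not depend
on Sections \ref{s:tree} and \ref{s:comp}.

\begin{proposition}\label{p:stab}
There exist $\delta,\varepsilon\in(0,1)$ with the following property. Let
$\Phi(X,y,t)$ be entire, real on $\R^3$ and odd in $y$, and suppose that
\begin{equation}\label{close}
\sup_{(y,t)\in\Pi}\bigl|\partial_X^r\Phi(-1,y,t)-6\,r!\,y\bigr|\le\varepsilon,
\qquad r=0,1,2,3 .
\end{equation}
Then $|\sN_\delta\Phi|>\varepsilon$ at some point of $[-1,1]\times\Pi$.
\end{proposition}
\begin{proof}
We take $\delta=\beta$ and $\varepsilon=\beta^2$, with $\beta\in(0,1)$
sufficiently small. In this proof $C$ and the constants in $O(\cdot)$ are
absolute. Suppose, for a contradiction, that $|\sN_\delta\Phi|\le\varepsilon$
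on $[-1,1]\times\Pi$.

\emph{Step 1: similarity variables.} For real $b$ with $|b|\le\beta/3$, and
for $-1\le X<b$, put $\xi=b-X$ and $\Psi=\Phi-\Phi_*$, with $\Phi_*$ as in
\eqref{pole}. Then
\begin{equation}\label{Psi}
\Psi_{XXXX}=\frac6\xi\Psi_{XXX}-\frac{6y}{\xi^2}\Psi_{XXy}
-\frac{12}{\xi^3}\Psi_X+\frac{36y}{\xi^4}\Psi_y+G,
\end{equation}
where
\begin{multline}\label{G}
G=\delta\bigl[2\Psi_{XXyy}-\delta\Psi_{yyyy}-\Box_\delta\Psi_t
-J(\Phi_*,\Psi_{yy})\bigr]\\
+J(\Psi,\Box_\delta\Psi)+\sN_\delta\Phi .
\end{multline}
Expand $\Psi=\sum\Psi_{jh}(X)y^jt^h$, over odd $j\ge1$ and all $h\ge0$, and
expand $G$ in the same way. Write $\mu=j+2h$, and define
$V_{jh}=(V^0_{jh},\dots,V^3_{jh})\in\R^4$ by
$$
V^r_{jh}=\xi^{\mu+r}\partial_X^r\Psi_{jh}.
$$
Let $s=-\log\xi$, and in this proof let a dot denote $d/ds=\xi\,d/dX$.
Omitting the indices of $V$, we obtain from \eqref{Psi}
\begin{equation}\label{V}
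\begin{aligned}
\dot V^r&=-(\mu+r)V^r+V^{r+1},\qquad r=0,1,2,\\
\dot V^3&=(3-\mu)V^3-6jV^2-12V^1+36jV^0+\xi^{\mu+4}G_{jh}.
\end{aligned}
\end{equation}
The matrix of this system has the eigenvector
$(1,\lambda,\lambda(\lambda+1),\lambda(\lambda+1)(\lambda+2))$, with
eigenvalue $\lambda-\mu$, whenever $\lambda$ is a root of
\begin{multline*}
\lambda(\lambda+1)(\lambda+2)(\lambda-3)+6j\lambda(\lambda+1)+12\lambda-36j\\
=(\lambda-2)(\lambda+3)(\lambda^2-\lambda+6j).
\end{multline*}
The four roots are distinct, with real parts $2,-3,\frac12,\frac12$. Also
$\mu\ge3$ unless $(j,h)=(1,0)$. So all eigenvalues have real part at most
$-\frac12$, with one exception. This is the eigenvalue $1$ for $(j,h)=(1,0)$,
whose eigenvector is $(1,2,6,24)$. Let $\zeta\in\R$ be the corresponding
coordinate of $V_{10}$ in the eigenbasis.

\emph{Step 2: the stable directions.} For $\mu<48$, let $[V_{jh}]$ be the sum
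of the moduli of the coordinates of $V_{jh}$ in the eigenbasis, with $\zeta$
left out. For $\mu\ge48$, let
$$
[V_{jh}]=\sum_{r=0}^3(\mu/2)^{3-r}|V^r_{jh}| .
$$
In the second case \eqref{V} and $j\le\mu$ show that the derivative of
$[V_{jh}]$ is at most $(12-\mu/2)[V_{jh}]+\xi^{\mu+4}|G_{jh}|$. The first
case involves only finitely many matrices. Hence, with $c=1/96$, for all
$(j,h)$ and almost all $s$,
\begin{equation}\label{lyap}
\frac d{ds}[V_{jh}]\le-c\mu[V_{jh}]+C\xi^{\mu+4}|G_{jh}|,\qquad
|\dot\zeta-\zeta|\le C\xi^5|G_{10}| .
\end{equation}
Put $S=\sum[V_{jh}]$ and $S_1=\sum\mu[V_{jh}]$. Since $\Phi$ is entire, these
series and the series of their derivatives converge locally uniformly in $s$.
In particular $S$ is locally Lipschitz. By construction, for $r\le3$,
\begin{equation}\label{equiv}
\sum_{j,h}\mu^{3-r}|V^r_{jh}|\le C(S+|\zeta|),\qquad
\sum_{j,h}\mu^{4-r}|V^r_{jh}|\le C(S_1+|\zeta|).
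\end{equation}

\emph{Step 3: the remainder.} For a power series $F=\sum F_{jh}y^jt^h$ let
$\|F\|_\xi=\sum|F_{jh}|\xi^{j+2h}$. This norm is submultiplicative, and
$\|y\|_\xi=\xi$. Cauchy's estimate gives $|F_{jh}|\le2^{-\mu}\sup_\Pi|F|$. As
$\xi\le\frac32$, it follows that $\|F\|_\xi\le C\sup_\Pi|F|$. Moreover,
$$
\xi^{r+r'+2r''}\bigl\|\partial_X^r\partial_y^{r'}\partial_t^{r''}\Psi\bigr\|_\xi
\le\sum_{j,h}\mu^{r'+r''}|V^r_{jh}|,\qquad r\le3 .
$$
Each term in the square bracket of \eqref{G} has at most four derivatives of
$\Psi$, of which at most two are in $X$. Each term of
$J(\Psi,\Box_\delta\Psi)$ is a first derivative times a third derivative.
Therefore \eqref{equiv} gives
\begin{equation}\label{Gbound}
\xi^4\|G\|_\xi\le C\bigl(\delta(S_1+|\zeta|)+(S+|\zeta|)^2+\varepsilon\bigr).
\end{equation}
Only indices with $\mu\le5$ contribute to the coefficient of $y^1t^0$ in the
square bracket. So $\xi^5|G_{10}|$ satisfies the same bound with $S$ in place
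of $S_1$. Now sum \eqref{lyap} over $(j,h)$. For small $\beta$ the term
$C\delta S_1$ is absorbed by $-cS_1$, and we find
\begin{equation}\label{box}
\dot S\le-\tfrac c2S+C\beta^2,\qquad|\dot\zeta-\zeta|\le C\beta^2,
\qquad\text{whenever }S\le\beta\text{ and }|\zeta|\le\beta .
\end{equation}

\emph{Step 4: shooting.} At $X=-1$ we have $\xi=1+b$, and \eqref{close} gives
$$
V^r_{10}=6\,r!\bigl((1+b)^{r+1}-1\bigr)+O(\varepsilon)=6b\,(r+1)!+O(\beta^2).
$$
For all other indices it gives $|V^r_{jh}|\le C(3/4)^\mu\varepsilon$. Since
$((r+1)!)_{r\le3}=(1,2,6,24)$, the initial values are
$$
\zeta=6b+O(\beta^2),\qquad S=O(\beta^2).
$$
By \eqref{box}, we have $S\le C\beta^2<\beta$ for as long as
$|\zeta|\le\beta$. But $\Phi$ is regular at $X=b$, so that
$V^0_{10}\to-6$ as $X\uparrow b$. By \eqref{equiv}, there must then be a
first $X\in[-1,b)$ at which $|\zeta|\ge\beta$. If $|\zeta|=\beta$ there, then
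$\dot\zeta$ has the sign of $\zeta$, by \eqref{box}, and $|\zeta|>\beta$
immediately afterwards.

Let $A_\pm$ be the set of $b\in[-\beta/3,\beta/3]$ for which there is
$X_1\in[-1,b)$ with $\pm\zeta(X_1)>\beta$ and $\pm\zeta>-\beta$ on
$[-1,X_1]$. We have just shown that these two sets cover the interval. They
are disjoint, and they are relatively open because $\zeta$ is continuous in
$(b,X)$. The initial value of $\zeta$ shows that $\pm\beta/3\in A_\pm$. This
contradicts the connectedness of the interval.
\end{proof}

\subsection{A lower bound for the discarded trees}\label{ss:lower}
\begin{theorem}\label{thm:seed}
The parameters $\rho$, $K$, $N$ can be chosen so that the following holds.
There are a closed disc $D\subset\{\re t>0\}$ and a constant $C$ such that,
for every $p\ge KN$, some frequency $k(p)=(Nn,q)\in\Gamma$ with $p<n\le2p$
satisfies
$$
\sup_{t\in D}|c_{k(p)}(t)|\ge\e^{-Cp}.
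$$
\end{theorem}
\begin{proof}
Take $\delta$ and $\varepsilon$ from Proposition \ref{p:stab}, and set
$\rho=\delta^{-1/2}$. Write $\tau(t)=\rho^2N^{-2}(t+10)$. The disc
$D_0=\tau(\{|t|\le5\})$ lies in $\Sigma$. For $p\ge KN$ define
$$
\Phi^{(p)}(X,y,t)=\rho^{-1}\phi^{(p)}\bigl(X/N,\rho y/N,\tau(t)\bigr).
$$
Then $\sN_\delta\Phi^{(p)}=\rho^{-1}N^{-4}\sN_1\phi^{(p)}$ at corresponding
points.

We first check \eqref{close}. We have
\begin{equation}\label{riem}
\partial_X^r\Phi^{(p)}(-1,y,t)
=\sum_{n\le p}(n/N)^r\e^{-n/N}\rho^{-1}g_n\bigl(\rho y/N,\tau(t)\bigr).
\end{equation}
By \eqref{point}, every odd $g\in\sB_n$ satisfies
\begin{equation}\label{point2}
|\rho^{-1}g(\rho y/N)|\le2N^{-1}\e^{n/(6N)}|g|_n,\qquad|y|\le2 .
\end{equation}
By Proposition \ref{p:tail}, for large $N$ the terms of \eqref{riem} with
$n>KN$ contribute on $\Pi$ at most
$$
\frac{14}N\sum_{n>KN}(n/N)^3\e^{-n/(3N)}
\le14\int_K^\infty\kappa^3\e^{-\kappa/3}\,d\kappa .
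$$
By Lemma \ref{l:head} and \eqref{point2}, the sum of the other terms
converges to $6y\int_0^K\kappa^r\e^{-\kappa}\,d\kappa$ as $N\to\infty$,
uniformly on $\Pi$. So we may fix first $K$, and then $N$, in such a way that
\eqref{close} holds for all $p\ge KN$. From now on constants may depend on
$\rho$, $K$, $N$, but not on $p$.

Let $m_p$ be the maximum of $|g_n(t)|_n$ over $p<n\le2p$ and $t\in D_0$. By
\eqref{sys}, the terms in \eqref{resid} can be written as
$$
r_n=\dot g_n+L_ng_n-\sum_{\substack{l+m=n\\ \max(l,m)>p}}B_{l,m}(g_l,g_m).
$$
Every term on the right contains a factor whose order lies in $(p,2p]$. Using
Cauchy's estimate for $\dot g_n$, Lemma \ref{l:ops} and Proposition
\ref{p:tail}, we get $|r_n(\tau(t))|_n\le\e^{Cp}m_p$ for $|t|\le4$. With a
larger $C$, it follows that
$$
|\sN_\delta\Phi^{(p)}|\le\e^{Cp}m_p\qquad\text{on }[-1,1]\times\Pi .
$$
Proposition \ref{p:stab} now gives $m_p>\varepsilon\e^{-Cp}$. Finally
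$|g_n|_n\le n(2n+1)\max_q|g_{n,q}|$ by \eqref{trig}, and the theorem follows
with $D=N^{-2}D_0$.
\end{proof}

\section{The singularities of solutions}\label{s:sing}
The parameters are now fixed as in Theorem \ref{thm:seed}. That theorem
concerns special complex data at complex times. We transfer it to real times
and to real data.

\subsection{From complex to real parameters}
We use the following compactness theorem (H\"ormander \cite[Theorem
4.1.9]{Ho}). Suppose that a sequence of subharmonic functions on a connected
open set is locally uniformly bounded above. Then either it tends to
$-\infty$ locally uniformly, or it has a subsequence converging in
$L^1_{\mathrm{loc}}$.

\begin{lemma}\label{l:psh}
Let $\Omega\subset\C^m$ be open and connected, and let $(F_p)$ be a locally
uniformly bounded sequence of holomorphic functions on $\Omega$. Suppose that
$\sup_\Lambda|F_p|\ge\e^{-Cp}$ for some compact $\Lambda\subset\Omega$ and all
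large $p$. Then
$$
\limsup_{p\to\infty}p^{-1}\log|F_p(x)|>-\infty
\qquad\text{for almost every }x\in\Omega\cap\R^m .
$$
If $E\subset\Omega\cap\R^m$ has positive Lebesgue measure, there is $C'$ such
that $\int_E|F_p|^2\,dx\ge\e^{-C'p}$ for all large $p$.
\end{lemma}
\begin{proof}
The functions $v_p=p^{-1}\log|F_p|$ are plurisubharmonic and locally
uniformly bounded above. No subsequence tends to $-\infty$ uniformly on
$\Lambda$. Hence, for large $p$, they form a bounded sequence in
$L^1_{\mathrm{loc}}(\Omega)$.

Fix $x\in\Omega\cap\R^m$. Let $H$ be a product of open upper half-discs
centred at $x_1,\dots,x_m$, with $\overline H\subset\Omega$. Let $v_*$ be a
common upper bound for the $v_p$ on $\overline H$, and let $H_0$ be a closed
ball inside $H$. By the $L^1$ bound, there are points $z_p\in H_0$ with
$v_p(z_p)\ge-C_1$. Let $\omega_p$ be the product of the harmonic measures of
the half-discs, seen from the coordinates of $z_p$. Subharmonicity in each
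variable gives
$$
\int(v_*-v_p)\,d\omega_p\le v_*-v_p(z_p)\le v_*+C_1 .
$$
Let $Q\subset\R^m$ be the product of the middle halves of the diameters. The
Poisson kernels are bounded below on $H_0\times Q$, so on $Q$ the measures
$\omega_p$ dominate a fixed multiple of Lebesgue measure. As $v_*-v_p\ge0$,
$$
\int_Q(v_*-v_p)\,dx\le C_2 .
$$
Countably many such cubes cover $\Omega\cap\R^m$. The first claim now follows
from Fatou's lemma. For the second, choose $Q$ so that $E'=E\cap Q$ has
positive measure $|E'|$. By Jensen's inequality,
\begin{equation*}
\int_{E'}|F_p|^2\,dx\ge|E'|\exp\bigl(2p\,(v_*-C_2/|E'|)\bigr).\qedhere
\end{equation*}
\end{proof}

\subsection{Blow-up of complex solutions}
\begin{theorem}\label{thm:blow}
Let $d\ge2$, $f=0$ and $T>0$. For all sufficiently large $|z|$, the solution
of \eqref{NS} whose initial condition is the complex trigonometric polynomial
$u^z$ of \eqref{uz} satisfies
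$$
T^*<T\qquad\text{and}\qquad\limsup_{t\uparrow T^*}\|u(t)\|_{L^\infty}=\infty .
$$
\end{theorem}
\begin{proof}
Let $\Omega$ be a connected open set, relatively compact in $\{\re t>0\}$,
which contains $D$ and $T/2$. Apply Lemma \ref{l:hol} to the span of the
pairs $(u^z,0)$. For small $z_0>0$, the map $U(u^{z_0},0,\cdot)$ is defined
and bounded on $\Omega$. Let $F_p$ be the component of its $k(p)$th Fourier
coefficient with the largest supremum on $D$. By Lemma \ref{l:id} and Theorem
\ref{thm:seed}, these functions satisfy the assumptions of Lemma \ref{l:psh}.
Hence there is $t\in(0,T)$ with
$$
\limsup_{p\to\infty}|c_{k(p)}(t)|^{1/p}>0 .
$$
For large $|z|$ the family $z^nc_k(t)$, $k=(Nn,q)\in\Gamma$, is then
unbounded. By Lemma \ref{l:id} this forces $T^*\le t$.

The usual estimate
$\frac d{dt}\|u\|_{H^s}^2\le C\|u\|_{L^\infty}^2\|u\|_{H^s}^2$ uses no
cancellation in the non-linearity, and so holds for complex solutions. For
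$s>d/2$ the $H^s$ norm controls the norm of $\W$. Therefore
$\|u(t)\|_{L^\infty}$ is unbounded on $[0,T^*)$.
\end{proof}

\subsection{The spectrum of real solutions}
Let $\mathscr P_M$ be the space of real fields in $\W$ with frequencies
$|k|\le M$, and let $M_0=KN^2+1$. This is an absolute constant.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\nu>0$. Let $Y$ be a finite dimensional vector space of
pairs $(u^0,f)$ of real fields in $\W$, which contains
$\mathscr P_{M_0}\times\{0\}$. Equip
$$
\sU=\{(u^0,f,t):(u^0,f)\in Y,\ 0<t<T^*(u^0,f)\}
$$
with Lebesgue measure. Then the solutions of \eqref{NS} have the following
properties.
\begin{enumerate}
\item For almost every point of $\sU$ we have $\rad u(t)<\infty$.
\item For every $E\subset\sU$ of positive measure there is $C$ such that
$$
\int_E\ \sum_{\kappa\le|k|\le3\kappa}|u_k(t)|^2\ge\e^{-C\kappa}
\qquad\text{for all large }\kappa .
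$$
\item If $Y$ consists of trigonometric polynomials and $E$ is compact, there
is $c>0$ such that this integral is at most $\e^{-c\kappa}$ for all large
$\kappa$.
\end{enumerate}
\end{theorem}
\begin{proof}
As before we may take $\nu=1$. Apply Lemma \ref{l:hol} with $Z=Y+\im Y$, and
let $\Omega$ be the connected component of $\sO$ containing
$\{0\}\times\{\re t>0\}$.

The set of real points of $\Omega$ is $\sU$. Indeed, the real points of $\sO$
are those of $\sU$, and each of them can be joined to $\{0\}\times(0,\infty)$
within $\sU$. One first decreases $t$ below the local existence time of the
segment from $(u^0,f)$ to zero, and then moves along that segment.

Since $D$ is compact, $\Omega$ contains $Z_0\times D$ for some ball $Z_0$
around zero in $Z$. Each pair $(u^z,0)$ lies in $Z$, by the choice of $M_0$.
So for small $z_0>0$ the compact set $\Lambda=\{(u^{z_0},0)\}\times D$ lies
in $\Omega$. Let $F_p$ be the component of the $k(p)$th Fourier coefficient
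of $U$ with the largest supremum on $\Lambda$. These functions are
holomorphic on $\Omega$, and are bounded by the continuous function $\|U\|$.
By Lemma \ref{l:id} and Theorem \ref{thm:seed},
$$
\sup_\Lambda|F_p|\ge\tfrac12z_0^{2p}\e^{-Cp},\qquad p\ge KN .
$$
Thus Lemma \ref{l:psh} applies. We have $Np<|k(p)|\le2p\sqrt{N^2+1}$, so the
first part of that lemma gives (1). For large $\kappa$ and
$p=\lceil\kappa/N\rceil$ we have $\kappa\le|k(p)|\le3\kappa$, so the second
part gives (2).

Part (3) is the classical direction \cite{FT}, and we include a short proof.
Enlarge $Y$ so that it is invariant under translations. There is $c>0$ such
that translating the data in $E$ by vectors $a\in\C^d$ with $|a|\le c$ gives
a compact subset of $\sO$. Such a translation multiplies the $k$th
coefficient of $U$ by $\e^{\im k\cdot a}$. This is clear for real $a$, and
extends to complex $a$ by holomorphy. Choosing $a=-\im ck/|k|$ gives
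$|u_k(t)|\le C\e^{-c|k|}$ on $E$, and (3) follows.
\end{proof}

\begin{remark}
The choice $Y=\mathscr P_M\times\{0\}$, with any $M\ge M_0$, gives the
statements of the introduction for the unforced equations. In particular, the
initial conditions for which $\rad u(t)<\infty$ at almost every $t<T^*$ are
dense, in the $C^\infty$ topology, among the smooth real fields in $\W$. For
$d=2$ one has $T^*=\infty$. The choice $Y=\mathscr P_M\times\R f$ covers
almost every multiple of any given force.
\end{remark}

\begin{remark}
The exceptional null set is not identified, and we have not tried to make
$M_0$ small. So the theorem does not decide the question for a particular
flow, such as the Taylor--Green vortex. It does not cover invariant measures
or the case $\nu=0$, and it does not say how the radius depends on the
Reynolds number. Neither theorem says anything about blow-up of real
solutions.
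\end{remark}

\begin{thebibliography}{99}
\bibitem{BFPRT} C. Bardos, U. Frisch, W. Pauls, S. S. Ray, E. S. Titi,
\emph{Entire solutions of hydrodynamical equations with exponential
dissipation}, Comm. Math. Phys. 293 (2010).
\bibitem{BRT} D. Bl\"omker, M. Romito, R. Tribe, \emph{A probabilistic
representation for the solutions to some non-linear PDEs using pruned
branching trees}, Ann. Inst. H. Poincar\'e Probab. Statist. 43 (2007).
\bibitem{BK} J. Bricmont, A. Kupiainen, \emph{Universality in blow-up for
nonlinear heat equations}, Nonlinearity 7 (1994).
\bibitem{Ca} R. E. Caflisch, \emph{Singularity formation for complex
solutions of the 3D incompressible Euler equations}, Physica D 67 (1993).
\bibitem{CDP} A. Cheskidov, M. Dai, S. Palasek, \emph{Cascade mechanisms for
Navier--Stokes blow-up}, arXiv:2609.26790 (2026).
\bibitem{DT} C. R. Doering, E. S. Titi, \emph{Exponential decay rate of the
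power spectrum for solutions of the Navier--Stokes equations}, Phys. Fluids 7
(1995).
\bibitem{FT} C. Foias, R. Temam, \emph{Gevrey class regularity for the
solutions of the Navier--Stokes equations}, J. Funct. Anal. 87 (1989).
\bibitem{FM} U. Frisch, R. Morf, \emph{Intermittency in nonlinear dynamics
and singularities at complex times}, Phys. Rev. A 23 (1981).
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial
differential operators I}, Springer, 1983.
\bibitem{Kr} R. H. Kraichnan, \emph{The structure of isotropic turbulence at
very high Reynolds numbers}, J. Fluid Mech. 5 (1959).
\bibitem{LJS} Y. Le Jan, A. S. Sznitman, \emph{Stochastic cascades and
3-dimensional Navier--Stokes equations}, Probab. Theory Related Fields 109
(1997).
\bibitem{LS1} D. Li, Ya. G. Sinai, \emph{Blow ups of complex solutions of the
3D Navier--Stokes system and renormalization group method}, J. Eur. Math.
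Soc. 10 (2008).
\bibitem{LS2} D. Li, Ya. G. Sinai, \emph{Singularities of complex-valued
solutions of the two-dimensional Burgers system}, J. Math. Phys. 51 (2010).
\bibitem{MZ} F. Merle, H. Zaag, \emph{Stability of the blow-up profile for
equations of the type $u_t=\Delta u+|u|^{p-1}u$}, Duke Math. J. 86 (1997).
\bibitem{MS} S. Montgomery-Smith, \emph{Finite time blow up for a
Navier--Stokes like equation}, Proc. Amer. Math. Soc. 129 (2001).
\bibitem{Pao} Y.-H. Pao, \emph{Structure of turbulent velocity and scalar
fields at large wavenumbers}, Phys. Fluids 8 (1965).
\bibitem{PMFB} W. Pauls, T. Matsumoto, U. Frisch, J. Bec, \emph{Nature of
complex singularities for the 2D Euler equation}, Physica D 219 (2006).
\bibitem{PM} R. P\'erez-Marco, \emph{Convergence or generic divergence of the
Birkhoff normal form}, Ann. of Math. 157 (2003).
\bibitem{PS} P. Pol\'a\v cik, V. \v Sver\'ak, \emph{Zeros of complex caloric
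functions and singularities of complex viscous Burgers equation}, J. Reine
Angew. Math. 616 (2008).
\bibitem{PJ} I. Proudman, K. Johnson, \emph{Boundary-layer growth near a rear
stagnation point}, J. Fluid Mech. 12 (1962).
\bibitem{SSF} C. Sulem, P.-L. Sulem, H. Frisch, \emph{Tracing complex
singularities with spectral methods}, J. Comput. Phys. 50 (1983).
\bibitem{To} A. A. Townsend, \emph{On the fine-scale structure of
turbulence}, Proc. Roy. Soc. London A 208 (1951).
\end{thebibliography}
\end{document}
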